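\documentclass[11pt]{article}

\title{The number of Reeb chords in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\op}{\operatorname}
\newcommand{\Ker}{\op{Ker}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\maketitle

\begin{abstract}
We prove that a Legendrian knot in a closed three-manifold with an arbitrary contact form has infinitely many geometrically distinct Reeb chords, unless the Reeb flow has exactly two embedded closed orbits and these contain all of the chords. There are always at least two geometrically distinct chords, and the number of chords of length at most $T$ grows at least linearly in $T$. Both bounds are sharp. This answers a question of Colin, Hryniewicz and Rechtman, who treated flows with a Birkhoff section.
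\end{abstract}

\section{Introduction}

\subsection{Counting Reeb chords}

Let $Y$ be a closed connected oriented $3$-manifold with a smooth contact form $\lambda$. We write $\xi=\Ker(\lambda)$ for the contact structure, $R$ for the Reeb vector field, and $\psi_t$ for its flow. A {\em Reeb orbit\/} is a closed orbit of $R$. A {\em chord\/} of a subset $S\subset Y$ is a trajectory $[0,T]\to Y$ of $R$, of {\em length\/} $T>0$, whose endpoints lie in $S$. It is {\em simple\/} if it does not meet $S$ at any time in $(0,T)$.

Every chord of a Legendrian knot is a concatenation of simple chords, and different simple chords have different images. So a Legendrian knot has infinitely many geometrically distinct chords exactly when it has infinitely many simple ones. Our main result is the following.

\begin{theorem}
\label{thm:main}
Let $\mc{K}$ be a Legendrian knot in $(Y,\lambda)$. Then one of the following holds:
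\begin{description}
\item{(a)} $\mc{K}$ has infinitely many simple chords.
\item{(b)} $\lambda$ has exactly two embedded Reeb orbits, $Y$ is $S^3$ or a lens space, $\mc{K}$ meets the two orbits alternately in finitely many points, and every chord of $\mc{K}$ lies on one of the two orbits.
\end{description}
In either case $\mc{K}$ has at least two simple chords.
\end{theorem}

Along the way we obtain a growth rate. Here all chords are counted, simple or not.

\begin{theorem}
\label{thm:growth}
For every Legendrian knot $\mc{K}$ in $(Y,\lambda)$ there exists $T_0>0$ such that for all $T>0$, the knot $\mc{K}$ has at least $\lfloor T/T_0\rfloor$ chords of length at most $T$.
\end{theorem}

Neither theorem assumes any nondegeneracy, and both are sharp:

\begin{example}
Let $Y$ be the ellipsoid $\pi|z_1|^2/p_1+\pi|z_2|^2/p_2=1$ in $\C^2$ with its standard contact form, where $p_1/p_2$ is irrational. The Reeb flow multiplies $z_j$ by $e^{2\pi it/p_j}$. A point of the Legendrian knot $Y\cap\R^2$ returns to this knot only if one of its coordinates is zero. In the quotient $Y/\{\pm1\}=\R P^3$ we get a knot with exactly two simple chords, and with $\lfloor 2T/p_1\rfloor+\lfloor 2T/p_2\rfloor$ chords of length at most $T$.
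\end{example}

The existence of one chord is the three-dimensional case of a conjecture of Arnold \cite{arnold}. It was proved by Mohnke \cite{mohnke} for the standard contact structure on $S^3$, and by Hutchings and Taubes \cite{cc1,cc2} in general. We will use their theorem. For recent work on the existence of one chord in higher dimensions, see \cite{bc,gzhou,shelukhin}.

The closest earlier result is due to Colin, Hryniewicz and Rechtman \cite{chr}. They showed that if the Reeb flow has a Birkhoff section, then every Legendrian knot has infinitely many chords. If the section is $\partial$-strong, they showed that there are at least two geometrically distinct chords, and infinitely many unless there are exactly two embedded Reeb orbits. Such sections exist for generic contact forms \cite{cdhr,cm}. They asked \cite[\S1.3]{chr} whether their two statements about infinitely many chords hold for every contact form. Theorems~\ref{thm:main} and~\ref{thm:growth} answer both parts of this question affirmatively.

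In place of a Birkhoff section we use a holomorphic curve through many points, which is supplied by embedded contact homology (ECH). We next record what we need from that theory.

\subsection{Embedded contact homology}
\label{sec:ech}

We refer to \cite{bn} for definitions. Suppose that $\lambda$ is nondegenerate and $c_1(\xi)$ is torsion. Let $s$ be the $\R$ coordinate on $\R\times Y$. Call an almost complex structure $J$ on $\R\times Y$ {\em admissible\/} if it is $\R$-invariant, $J\partial_s=R$, and $J$ restricts to a complex structure on $\xi$ compatible with $d\lambda$. For generic admissible $J$, we use the part of the ECH chain complex over $\Z/2$ which is generated by nullhomologous orbit sets. Each nullhomologous orbit set $\alpha$ has a degree $I(\alpha)\in\Z$, and a holomorphic current $\mc{C}$ from $\alpha$ to $\beta$ has ECH index $I(\mc{C})=I(\alpha)-I(\beta)$. The homology depends only on $(Y,\xi)$ and has an endomorphism $U$ of degree $-2$. If $\sigma$ is a nonzero class, then $c_\sigma(\lambda)$ is the least $L$ such that $\sigma$ is represented by a sum of orbit sets of action at most $L$.

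\begin{description}
\item{(Index)} If $J$ is generic, and $u$ is the union of the distinct components of a holomorphic current $\mc{C}$ other than trivial cylinders, then the Fredholm index satisfies $0\le\op{ind}(u)\le I(\mc{C})$. See the proof of \cite[Prop.\ 3.7]{bn}.
\item{(Growth)} There are nonzero homogeneous classes $\sigma_1,\sigma_2,\ldots$ with $U\sigma_{k+1}=\sigma_k$ \cite[Prop.\ 2.3]{chp}, and $c_{\sigma_k}(\lambda)=O(\sqrt{k})$ \cite[Thm.\ 1.3]{chram}. Moreover $c_\sigma(h\lambda)\le\max(h)\,c_\sigma(\lambda)$ for positive functions $h$. The numbers $c_\sigma$ extend by continuity to degenerate forms, with the same properties.
\item{(Cobordism)} Remove $N$ disjoint irrational ellipsoids from the interior of $([-1,1]\times Y,d(e^s\lambda))$. The chain complex of the boundary of each ellipsoid has zero differential and generators $\zeta_0=\emptyset,\zeta_1,\zeta_2,\ldots$. By \cite[\S3]{chram}, the resulting cobordism induces the map
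\[
\sigma\longmapsto\sum_{k_1,\ldots,k_N\ge0}U^{k_1+\cdots+k_N}\sigma\otimes\zeta_{k_1}\otimes\cdots\otimes\zeta_{k_N}.
\]
Take any compatible almost complex structure on the completed cobordism which is admissible and generic on the ends. Then below any given action this map is induced by a chain map, and a coefficient of the chain map is nonzero only if there is a broken holomorphic current between the corresponding orbit sets. See \cite[Thm.\ 1.9]{cc2} and \cite[Thm.\ 3.5]{beyond}.
\end{description}

From these facts we will get a holomorphic curve through $N$ given points, whose action is $O(\sqrt{N})$ and whose Euler characteristic is $O(N)$. Extracting curves through $N$ points from ECH is an idea of Hutchings \cite{elementary}. Bounds on the topology of ECH curves when $c_1(\xi)$ is torsion were used in \cite{chp}.

\subsection{Packing graphs}

The central step of the proof limits how many nearly Legendrian graphs can be placed in $Y$ without creating short chords. Suppose we have $N$ such graphs, and thicken them to disjoint flow boxes of a fixed height. Take a holomorphic curve through one point over each box. Its action is much smaller than $N$, so in a typical box the curve can hardly move in the Reeb direction. It must therefore spread along the graph. If each graph has very negative Euler characteristic, this gives the curve too much topology, unless many cycles of the graphs bound discs transverse to $R$. By Stokes' theorem, a Legendrian cycle cannot bound such a disc.

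A single chord of $\mc{K}$ lets us join translates of $\mc{K}$ under the flow into a Legendrian graph with very negative Euler characteristic. If there were few chords, then we could place arbitrarily many translates of this graph in $Y$. This leads to Theorem~\ref{thm:growth}.

If $\mc{K}$ has only finitely many simple chords, it follows that $\mc{K}$ meets a Reeb orbit. We then build graphs from translates of an arc of $\mc{K}$ which ends on Reeb orbits. This time transverse discs can exist, and we assemble them into two annuli of small area. The annuli cut $Y$ into pieces which are punctured spheres, by a theorem of Eliashberg and Hofer. If there were a third Reeb orbit, then surgery along it would put extra topology into one of the pieces, which gives a contradiction. The same surgery removes the assumption that $c_1(\xi)$ is torsion.

\paragraph{Contents of the rest of the paper.}
The result on graphs is stated in \S\ref{sec:graphs} and proved in \S\ref{sec:capproof}. The surgery is described in \S\ref{sec:surgery}, and Theorem~\ref{thm:growth} is proved in \S\ref{sec:growth}. Arcs ending on Reeb orbits are studied in \S\ref{sec:rational} and \S\ref{sec:irrational}, and the proof of Theorem~\ref{thm:main} concludes \S\ref{sec:irrational}.

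\section{Transverse graphs and caps}
\label{sec:graphs}

To state the result on graphs we need several definitions. Below, ``transverse'' means transverse to $R$, and transverse surfaces are oriented by the area form $d\lambda$.

\paragraph{Graphs.}
A {\em transverse graph\/} is a connected set $G\subset Y$ which is a finite union of embedded compact arcs and circles, nowhere tangent to $R$, meeting only in T-junctions. At a T-junction exactly two of them meet, at an endpoint of one and an interior point of the other, and their tangent lines together with $R$ span $TY$. The {\em vertices\/} of $G$ are the endpoints of the arcs. We measure the failure of $G$ to be Legendrian by
\[
\|G\|=\int_G|\lambda|.
\]
A transverse graph is a spine of a compact embedded transverse surface $F$, which we call a {\em ribbon\/}. Near $G$, the ribbon is unique up to pushing along the flow. Each oriented component of $\partial F$ retracts to a closed path in $G$, called a {\em boundary cycle\/}.

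\paragraph{Caps.}
A {\em cap\/} for a boundary cycle $b$ is a transverse immersion $F\cup D^2\to Y$ extending the inclusion of some ribbon $F$, where the disc is attached along the component of $\partial F$ corresponding to $b$. By Stokes' theorem,
\begin{equation}
\label{eqn:stokes}
\mbox{if $b$ has a cap, then }\int_b\lambda<0.
\end{equation}

\paragraph{Separation.}
A subset of $Y$ is {\em $a$-separated\/} if it has no chord of length at most $2a$. For a finite disjoint union of transverse graphs, this is equivalent to saying that the flow embeds $[-a,a]\times F$ in $Y$, where $F$ is a union of sufficiently thin ribbons. In particular the condition persists under small perturbations of the graphs and of $\lambda$.

\paragraph{Controlled forms.}
We need estimates that are uniform over a family of contact forms. Fix a contact form $\lambda_*$ on $Y$ with kernel $\xi$, and a constant $C_0$. Let $S\xi$ denote the circle bundle of rays in $\xi$.

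\begin{definition}
\label{def:controlled}
A contact form $\lambda$ is {\em controlled\/} by $(\lambda_*,C_0)$ if:
\begin{description}
\item{(i)} $\lambda=h\lambda_*$ with $0<h<C_0$.
\item{(ii)} Every Reeb orbit of $\lambda$ has period greater than $1/C_0$.
\item{(iii)} There is a closed $1$-form $\omega$ on $S\xi$, with integral $1$ over the fibers, such that $|\omega(\widehat{R})|<C_0$, where $\widehat{R}$ generates the linearized Reeb flow on $S\xi$.
\end{description}
\end{definition}

These conditions are open in the $C^\infty$ topology on $h$. Condition (iii) implies that $c_1(\xi)$ is torsion.

\begin{theorem}
\label{thm:cap}
Fix $(Y,\lambda_*,C_0)$, an open set $O\subset Y$, a compact set $Z\subset O$, a number $a>0$ and an integer $m$. Then there exist $\epsilon>0$ and $N$ with the following property. Let $\lambda$ be a nondegenerate controlled contact form which equals $\lambda_*$ on $O$. Let $G_1,\ldots,G_N$ be disjoint transverse graphs such that:
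\begin{itemize}
\item each $G_i$ has at most $m$ vertices, and $\|G_i\|<\epsilon$;
\item $\bigcup_iG_i$ is $a$-separated, and $\psi_t(G_i)\cap\overline{O}=\emptyset$ for $|t|\le a$.
\end{itemize}
Then for some $i$, at least $-\chi(G_i)-24$ boundary cycles of $G_i$ have caps disjoint from $Z$.
\end{theorem}

The value $24$ is not important, only the fact that it is a universal constant.

\section{Proof of the capping theorem}
\label{sec:capproof}

We begin with the holomorphic curves. If $u:\Sigma\to\R\times Y$ is a punctured holomorphic curve with no component covering a trivial cylinder, then the $\xi$-component of $du$ has finitely many zeros \cite{hwz}. Let $z(u)$ denote their number, counted with multiplicity. Away from these zeros, the projection of $u$ to $Y$ is an orientation-preserving transverse immersion.

\begin{lemma}
\label{lem:curve}
There is a constant $C$, depending only on $(Y,\lambda_*,C_0)$, such that the following holds for $N\ge C$. Let $\lambda$ be nondegenerate and controlled, let $J$ be generic and admissible, and let $y_1,\ldots,y_N\in Y$ be distinct points not on any Reeb orbit. Then there is a holomorphic curve $u:\Sigma\to\R\times Y$ as above, through all of the points $(0,y_i)$, whose positive ends have total action $L\le C\sqrt{N}$, and such that
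\begin{equation}
\label{eqn:topology}
-\chi(\Sigma)+b_0(\Sigma)+z(u)\le 5N.
\end{equation}
\end{lemma}

\begin{proof}
By the Growth property and condition (i), the class $\sigma_{N+1}$ is represented by a homogeneous cycle of action at most $C\sqrt{N}$. Apply the Cobordism property to ellipsoids of diameter less than $\delta$ centered at the points $(0,y_i)$. Use an almost complex structure which, after a reparametrization of $s$, agrees with $J$ outside the $2\delta$-balls around these points. Since $U^N\sigma_{N+1}\neq0$, there is a broken current from some orbit set $\alpha$ in our cycle to $\beta\otimes\zeta_1\otimes\cdots\otimes\zeta_1$, where $I(\alpha)-I(\beta)=2N$. Its cobordism level has a negative end on each ellipsoid. By Stokes' theorem, a component with such an end must leave a fixed small ball around $(0,y_i)$.

Now let $\delta\to0$ along a sequence for which $\alpha$ and $\beta$ are constant. Gromov compactness for currents \cite[\S5]{bn} gives a limit away from the points $(0,y_i)$. The limit of the cobordism levels accumulates at each of these points and has finite area near them. It therefore extends across them as a closed current, which is a holomorphic current by \cite{rt}. We obtain a broken $J$-holomorphic current in $\R\times Y$ from $\alpha$ to $\beta$, with one level passing through all of the points $(0,y_i)$. Let $u$ be the union of the distinct nontrivial components of that level. It contains the points because no $y_i$ is on a Reeb orbit. The Index property, applied to all of the levels, gives $\op{ind}(u)\le2N$.

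Choose trivializations $\tau$ of $\xi$ over the Reeb orbits at the ends of $u$. Then
\[
\op{ind}(u)=-\chi(\Sigma)+\mu,\qquad \mu=2c_\tau(u)+\sum\pm\op{CZ}_\tau(\gamma),
\]
where the sum is over the ends, with their signs. Let $\omega_\tau(\gamma)$ be the integral of $\omega$ over a $\tau$-constant section along $\gamma$. By Stokes' theorem $c_\tau(u)=\sum\pm\omega_\tau(\gamma)$. If $\theta_\tau(\gamma)$ is the rotation number, then $|\op{CZ}_\tau(\gamma)-2\theta_\tau(\gamma)|\le1$. Moreover $\theta_\tau(\gamma)+\omega_\tau(\gamma)$ is the average, per period, of the integral of $\omega$ along a trajectory of $\widehat{R}$ over $\gamma$. By (iii) its absolute value is at most $C_0$ times the action of $\gamma$. By (ii), the curve $u$ has at most $2C_0L$ ends and at most $C_0L$ components. Hence $|\mu|\le6C_0L$.

Finally, the asymptotic winding bounds of \cite{hwz} give $z(u)\le-\chi(\Sigma)+\mu/2$. The left side of \eqref{eqn:topology} is thus at most $4N+10C_0L$, which is at most $5N$ when $N$ is large.
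\end{proof}

Next we parametrize the ribbons in a uniform way.

\begin{lemma}
\label{lem:model}
Given $m$, there are a constant $C$ and finitely many pairs $(P,G_0)$, each consisting of a compact oriented Riemannian surface and a spine in its interior, with the following property. If $G$ is a transverse graph with between $1$ and $m$ vertices and $\|G\|<\epsilon$, then for one of these pairs there are orientation-preserving embeddings $\iota:P\to Y$ onto arbitrarily thin ribbons of $G$, with $\iota(G_0)=G$ and $|\iota^*\lambda|\le C\epsilon$ pointwise.
\end{lemma}

\begin{proof}
There are finitely many combinatorial types of $G$ with its ribbon. For each type, glue $P$ from one unit square for each vertex and one for each edge, and form $G_0$ from the midlines, so that every edge has length $2$. Since $\|G\|<\epsilon$, we can parametrize $G$ by $G_0$, smoothly along each arc and circle, so that $|\lambda|\le\epsilon$ on the velocity vectors. Extend this to an orientation-preserving embedding $\iota_0$ of a neighborhood of $G_0$ into a ribbon.

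Fix a smooth map $\varrho:P\to G_0$ which collapses each vertex square to its center, and which on each edge square has the form $(x,y)\mapsto(g(x),0)$ with $g$ nondecreasing. For $\delta\in(0,1)$, the map $\varrho_\delta=(1-\delta)\varrho+\delta\op{id}$, defined using the flat coordinates, is an embedding which preserves $G_0$. As $\delta\to0$, the form $\varrho_\delta^*\iota_0^*\lambda$ converges uniformly to $\varrho^*\iota_0^*\lambda$, whose norm is at most $\epsilon\max|g'|$. Take $\iota=\iota_0\circ\varrho_\delta$ with $\delta$ small.
\end{proof}

The remaining argument is a length-area estimate, in the spirit of Ahlfors' theory of covering surfaces \cite{ahlfors}.

\begin{proof}[Proof of Theorem~\ref{thm:cap}.]
We first fix some data for each pair $(P,G_0)$ in Lemma~\ref{lem:model}. Choose an orientation-preserving immersion $P\to\C$. From now on we use the resulting metric, area form $dA$ and complex structure on $P$. Let $P'$ be a slightly smaller copy of $P$, with smooth boundary, and let $H$ be the $1$-skeleton of a smooth triangulation of $P'$. Fix a vertex $v_0$ of $H$. Choose $r>0$ so small that for $y\in\C$ with $|y|<r$, the translate $P'+y$ is defined in the interior of $P$ and still has $G_0$ as a spine. Also fix an admissible $J_*$ for $\lambda_*$.

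Let $C_H$ denote constants depending only on these data. We will choose small numbers $\ell_0\in(0,a/4)$ and $\eta>0$, then $\epsilon$ small, and then $N$ large. Constants denoted by $C$ may depend on $a$, $\ell_0$ and $\eta$, but not on $\epsilon$, $N$, $\lambda$ or the graphs. Suppose that the conclusion of the theorem fails. Then every $G_i$ has negative Euler characteristic, and so has a vertex. We reach a contradiction in five steps.

{\em Step 1.\/} We choose the curve. Lemma~\ref{lem:model} gives disjoint flow boxes $[-a,a]\times P_i\subset Y\setminus\overline{O}$ around the graphs, on which
\[
\lambda=dt+\beta,\qquad |\beta|\le C\epsilon,
\]
where $\beta$ is a $1$-form on $P_i$. In each box, projection identifies $\xi$ with $TP_i$. Choose a generic admissible $J$ which is close to $J_*$ over $O$, and whose restriction to $\xi$ in each box is close to the complex structure of $P_i$. Choose $y_i\in\{0\}\times P_i$, within distance $r/2$ of $v_0$, and not on any of the countably many Reeb orbits. Let $u$ be given by Lemma~\ref{lem:curve}, and define
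\[
\Omega_i=u^{-1}\left((-a,a)^2\times\op{int}(P_i)\right),\qquad E_i=\int_{\Omega_i}ds\wedge\lambda .
\]
The integrand is nonnegative, and the integral of $\lambda$ over any regular level set of $s$ in $\Sigma$ is at most $L$. So $\sum_iE_i\le2aL$, and at least half of the boxes satisfy $E_i\le4aL/N\le C/\sqrt{N}$. Call these boxes {\em good\/}. In Steps 2--4 we work in one good box and drop the index $i$.

{\em Step 2.\/} We choose a translate of $H$. The projection $\pi:\Omega\to P$ is an orientation-preserving, nearly conformal local diffeomorphism outside a finite set. For almost every $y$, the graph $H+y$ contains no critical value of $\pi$. For such $y$, let $D(y)$ be the integral of $(|ds|+|\lambda|)^2$ over $\pi^{-1}(H+y)$, with norms and arc length pulled back from $P$. On a holomorphic curve, $ds$ and $\lambda$ are orthogonal and have equal length. So by Fubini's theorem,
\[
\int_{|y|<r}D(y)\,dy\le CE.
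\]

Let $n(y)$ be the number of points in $\pi^{-1}(v_0+y)$ at which $|s|+|t|<a/8$. On $(-a,a)^2\times P$, the structure $J$ is $C^0$-close to the product complex structure. The constant in the monotonicity lemma \cite[Prop.\ 4.3.1]{sikorav} needs only such $C^0$ control. Hence $u$ has Euclidean area at least $1/C$ in the ball of radius $\min(r/2,a/16)$ around $(0,y_i)$. The area element of $u$ is at most $C(ds\wedge\lambda+\pi^*dA)$. When $N$ is large, $E$ is small, and it follows that $\int_{|y|<r}n(y)\,dy\ge1/C$. We can therefore fix $y$ such that $n=n(y)$ and $D=D(y)$ satisfy
\begin{equation}
\label{eqn:D}
n\ge1,\qquad D\le CEn.
\end{equation}
From now on we write $H$, $P'$ and $v_0$ for their translates by $y$.

{\em Step 3.\/} We find a graph in $\Omega$ which is nearly a covering space of $H$. A {\em node\/} is a point of $\Omega$ over a vertex of $H$ at which $|s|+|t|\le a/2$. There are finitely many nodes because $u$ is proper. Given a node $x$ and an oriented edge $e$ starting at $\pi(x)$, lift $e$ starting from $x$, and stop if the integral of $|ds|+|\lambda|$ reaches $\ell_0$. Since $dt=\lambda-\beta$ and $\epsilon$ is small, the lift stays in a compact subset of $\Omega$ until then. Let $\ell(x,e)\le\ell_0$ be the integral over the path obtained. If $\ell(x,e)<\ell_0$, then all of $e$ lifts. In this case we call the lift {\em short\/} and denote its endpoint by $xe$. If the lift is not short, then the value of any function at $xe$ is understood to be zero. By the Cauchy-Schwarz inequality,
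\begin{equation}
\label{eqn:ell}
\sum_{x,e}\ell(x,e)^2\le CD.
\end{equation}

To deal with the periods of $\beta$, let $\widehat{H}\to H$ be the universal abelian cover. Its deck group is free abelian. So it has a finite set of vertices $\mc{F}$, spanning a connected subgraph and containing a lift $\hat{v}_0$ of $v_0$, such that at most $\eta|\mc{F}|$ edges leave $\mc{F}$. We choose $\mc{F}$ depending only on $\eta$ and the abstract graph $H$. Let $B$ be the primitive of $\beta$ on $\widehat{H}$ with $B(\hat{v}_0)=0$. If $\epsilon$ is small then $|B|\le a/6$ on $\mc{F}$. For $\hat{v}\in\mc{F}$ lying over a vertex $v$, define
\[
w_{\hat{v}}(x)=\max\left(0,\;1-\frac{3}{a}\big(|s(x)|+|t(x)+B(\hat{v})|\big)\right)
\]
if $\pi(x)=v$, and $w_{\hat{v}}(x)=0$ otherwise. This function is supported on the nodes. Its $\ell^2$ norm $\nu$ for $\hat{v}=\hat{v}_0$ is at least $\sqrt{n}/2$.

Suppose that $e$ lifts to an edge of $\widehat{H}$ from $\hat{v}\in\mc{F}$ to $\hat{v}'\in\mc{F}$. Since $dt+dB=\lambda$, we have
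\begin{equation}
\label{eqn:w}
w_{\hat{v}}(x)\le w_{\hat{v}'}(xe)+C\ell(x,e).
\end{equation}
This also holds when the lift is not short, since then $\ell(x,e)=\ell_0$. The map $x\mapsto xe$ is injective where it is defined. So by \eqref{eqn:D} and \eqref{eqn:ell}, the $\ell^2$ norms of $w_{\hat{v}}$ and $w_{\hat{v}'}$ differ by at most $C\sqrt{E}\,\nu$. For $N$ large, all of these norms therefore lie in $[\nu/2,2\nu]$.

Let $W=\sum_{\hat{v}\in\mc{F}}w_{\hat{v}}^2$. Then $\sum_xW(x)\ge|\mc{F}|\nu^2/4$, and for $N$ large,
\[
\sum_{x,e}\max\big(0,W(x)-W(xe)\big)\le4\eta|\mc{F}|\nu^2+C\sqrt{E}\,\nu^2\le17\eta\sum_xW(x).
\]
Here the first term in the middle comes from the edges leaving $\mc{F}$, and the second from \eqref{eqn:w} and Cauchy-Schwarz. Writing both ends of this inequality as integrals over $c>0$, we find a nonempty set $V=\{W>c\}$ with at most $17\eta|V|$ {\em defects\/}. A defect is a pair $(x,e)$ with $x\in V$ for which the lift is not short or $xe\notin V$.

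Let $\widetilde{H}\subset\Omega$ be the embedded graph consisting of $V$ and the short lifts with both endpoints in $V$. Let $d$ be $|V|$ divided by the number of vertices of $H$. Because $H$ is connected, the number of points of $V$ over each vertex is within $C_H\eta d$ of $d$. Hence
\begin{equation}
\label{eqn:chi}
-\chi(\widetilde{H})\ge\big(-\chi(H)-C_H\eta\big)d.
\end{equation}
Moreover $d\ge1$ if $\eta$ is small. Otherwise there would be fewer than one defect, so $\widetilde{H}$ would be a covering space of $H$ of degree $d<1$.

{\em Step 4.\/} We count the discs attached to $\widetilde{H}$. Consider the components of the complement in $\Sigma$ of the graphs $\widetilde{H}$ from all of the good boxes. Call such a component a {\em disc face\/} if it is a relatively compact open disc on which the $\xi$-component of $du$ does not vanish. Each disc face is attached along one boundary cycle of one of the graphs, and different faces use different cycles.

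Suppose that a disc face $\Delta$ is attached along a boundary cycle of $\widetilde{H}$ which maps with degree one to the outer boundary cycle of $H$ along a component of $\partial P'$. Project $\Delta$ to $Y$, and near its boundary push it along the flow, inside the box, to $\{t=0\}$. Together with $P'$, this gives a cap for the corresponding boundary cycle of $G$.

This cap is disjoint from $Z$ if $\ell_0$ is small. Indeed, for any $s_0$, the function $g(s)=2+\arctan(s-s_0)$ satisfies
\[
\int_\Delta d(g\lambda)\le4\int_{\partial\Delta}|\lambda|\le C_H\ell_0 .
\]
The integrand on the left is nonnegative, and it controls the area of $u$ in $(s_0-1,s_0+1)\times O$. The boundary of $\Delta$ lies outside $\R\times O$. So if $u(\Delta)$ met $\{s_0\}\times Z$, then monotonicity would bound the integral from below by a positive constant depending only on $\lambda_*$, $J_*$, $O$ and $Z$. We choose $\ell_0$ to rule this out.

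Let $n_t$ be the number of triangles in $P'$, let $n_b$ be the number of boundary cycles of $G$, and let $n_c$ be the number of these which have caps disjoint from $Z$. At most $C_H\eta d$ boundary cycles of $\widetilde{H}$ pass through a vertex with a defect. Every other one covers one of the $n_t+n_b$ boundary cycles of $H$, and the total degree over each of the latter is at most $(1+C_H\eta)d$. Over the $n_b-n_c$ cycles without a cap, a disc face has degree at least two. So the number $f$ of disc faces attached to $\widetilde{H}$ satisfies
\[
f\le\left(n_t+n_c+\frac{n_b-n_c}{2}+C_H\eta\right)d.
\]
By assumption, $k=-\chi(G)-n_c$ is at least $25$. We also have $\chi(H)+n_t=\chi(G)$ and $n_b\le2-\chi(G)$, so that $n_b-n_c\le k+2$. Together with \eqref{eqn:chi}, this gives
\begin{equation}
\label{eqn:eleven}
-\chi(\widetilde{H})-f\ge\left(\frac{k}{2}-1-C_H\eta\right)d\ge11,
\end{equation}
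provided that $\eta$ was chosen small enough.

{\em Step 5.\/} The Euler characteristic of $\Sigma$ is the sum of the Euler characteristics of the graphs $\widetilde{H}_i$ and of their complementary components. A complementary component with positive Euler characteristic is an open disc. It is then a disc face, or it contains a zero counted by $z(u)$, or it is an entire component of $\Sigma$. Summing \eqref{eqn:eleven} over the good boxes, we get
\[
\frac{11N}{2}\le\sum_i\big(-\chi(\widetilde{H}_i)-f_i\big)\le-\chi(\Sigma)+z(u)+b_0(\Sigma).
\]
This contradicts \eqref{eqn:topology}.
\end{proof}

\section{Surgery along Reeb orbits}
\label{sec:surgery}

Now let $\lambda$ be an arbitrary contact form on $Y$. In this section we modify $(Y,\lambda)$ near finitely many Reeb orbits so that Theorem~\ref{thm:cap} applies.

Let $\gamma$ be an embedded Reeb orbit of period $p$. We use coordinates $(t,\rho,\varphi)$ near $\gamma$, where $t\in\R/\Z$ is proportional to the time along $\gamma$, and where $\rho=\pi r^2$ and $\varphi\in\R/\Z$ come from polar coordinates on a disc. The model form
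\begin{equation}
\label{eqn:model}
\lambda_\theta=(p-\theta\rho)\,dt+\rho\,d\varphi
\end{equation}
has Reeb vector field $(\partial_t+\theta\partial_\varphi)/p$. By the neighborhood theorem for transverse knots \cite{geiges}, the coordinates can be chosen so that $\lambda=h\lambda_\theta$, with $h=1$ along $\gamma$. Since $\gamma$ is a Reeb orbit, $h=1+O(r^2)$. If $\gamma$ has rational rotation number, we take $\theta=0$. Otherwise we take $\theta$ to be the rotation number, and choose the coordinates so that the linearized flow along $\gamma$ is the uniform rotation given by $\lambda_\theta$. The Hessian of $h$ then vanishes along $\gamma$, so $h=1+O(r^3)$.

\begin{proposition}
\label{prop:surgery}
Any finite union of embedded Reeb orbits is contained in a finite union $\mc{B}$ of embedded Reeb orbits for which there exist:
\begin{itemize}
\item a closed connected $3$-manifold $Y'$ containing $Y\setminus\mc{B}$ as an open subset,
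\item a sequence of contact forms $\lambda^{(k)}$ on $Y'$, all controlled by the same pair $(\lambda_*,C_0)$,
\end{itemize}
with the following properties:
\begin{description}
\item{(a)} On $Y\setminus\mc{B}$, the form $\lambda^{(k)}$ has kernel $\xi$ and equals $\lambda$ outside a neighborhood of $\mc{B}$ which shrinks to $\mc{B}$ as $k\to\infty$. It extends smoothly to $Y$, and near each orbit in $\mc{B}$ with irrational rotation number it converges to $\lambda$ in $C^2$.
\item{(b)} For each orbit in $\mc{B}$, the coordinates $(t,\rho,\varphi)$ extend in $Y'$ to $\rho\ge-3$. There is $\rho_k>0$ such that $\lambda^{(k)}=\lambda_*=\lambda_\theta$ on the collar $\{-3\le\rho\le\rho_k\}$.
\item{(c)} On the side away from this collar, each torus $\{\rho=-3\}$ bounds the connected sum of a solid torus and $\R P^3$.
\end{description}
\end{proposition}

\begin{proof}
{\em Step 1.\/} We construct $Y'$. The class $c_1(\xi)$ is even, so $c_1(\xi)+2\op{PD}(\Gamma)=0$ for some $\Gamma\in H_1(Y)$. Taubes \cite{taubes} proved that for any contact form, such a class $\Gamma$ is represented by a positive combination of Reeb orbits. Include these orbits in $\mc{B}$. Then $c_1(\xi)$ vanishes on $Y\setminus\mc{B}$.

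Compactify $Y\setminus\mc{B}$ by adding a torus $\{\rho=0\}$ for each orbit, and attach collars $\{-3\le\rho\le0\}$, to obtain a manifold $M_0$. The kernel of $H_1(\partial M_0;\Q)\to H_1(M_0;\Q)$ is Lagrangian, and every Lagrangian subspace is transverse to some coordinate Lagrangian. So we can choose a meridian or a longitude on each torus such that the chosen curves are linearly independent in $H_1(M_0;\Q)$. Let $Y'$ be obtained by Dehn filling along these curves, and then taking a connected sum with $\R P^3$ inside each new solid torus. The linear independence implies that $H_2(M_0;\Q)\to H_2(Y';\Q)$ is onto.

{\em Step 2.\/} We construct the forms. Formula \eqref{eqn:model} defines a contact form on the added collars. Extend it over each solid torus in the usual way \cite[\S4.1]{geiges}, by continuing the plane curve $(p-\theta\rho,\rho)$ around the origin until the form vanishes on the filling slope. Then take a contact connected sum with $\R P^3$ in the interior. Near each orbit, on $\{\rho>0\}$, define
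\[
\lambda^{(k)}=\big(1+g(kr)(h-1)\big)\lambda_\theta,
\]
where $g:[0,\infty)\to[0,1]$ vanishes near $0$ and equals $1$ on $[1,\infty)$. We consider only $k\ge k_0$ with $k_0$ large, and put $\lambda_*=\lambda^{(k_0)}$. Properties (a)--(c) are now clear. All of these forms have the same kernel $\xi'$, and $c_1(\xi')$ is torsion by Step 1.

{\em Step 3.\/} We check Definition~\ref{def:controlled}. Condition (i) is clear. The set $Y\setminus\mc{B}$ is invariant under the Reeb flow of $\lambda^{(k)}$, and on its complement the flow does not depend on $k$. Regarded on $Y$, the forms $\lambda^{(k)}$ are bounded in $C^2$ and converge to $\lambda$ in $C^1$. So their Reeb vector fields are bounded in $C^1$ and converge to $R$ in $C^0$. This gives (ii).

Since $c_1(\xi')$ is torsion, $S\xi'$ has a closed $1$-form $\omega$ with integral $1$ on the fibers. Fix a collar $\{-3\le\rho\le\rho_*\}$ for each orbit, large enough that the forms $\lambda^{(k)}$ agree outside these collars. Given a metric on $\xi'$ over the collar which is invariant under translations of $t$ and $\varphi$, let $\alpha\in\R/\Z$ be the angle measured from $\partial_\rho$. After adding an exact form, we may assume that over the collar $\omega=d\alpha+c\,dt+c'\,d\varphi$, with $c$ and $c'$ constant. This formula continues to define a global closed form if we change the metric in the interior of the collar.

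For $\lambda^{(k)}$, use a metric which is pulled back from the Euclidean disc where $\rho\ge\rho_k$. On $\{\rho\le\rho_k\}$ the flow is a fixed translation, so $\alpha$ is constant along the linearized flow. On $\{\rho\ge\rho_k\}$, the function $\alpha+\varphi$ is the angle in Cartesian coordinates. The Reeb vector fields are bounded in $C^1$ on $Y$ and tangent to the orbit, so $t$, $\varphi$ and $\alpha+\varphi$ vary at uniformly bounded rates. This gives (iii).
\end{proof}

As a first consequence we get a statement about all contact forms.

\begin{corollary}
\label{cor:packing}
Given $(Y,\lambda)$, $a>0$ and $m$, there exist $\epsilon>0$ and $N$ with the following property. Let $G_1,\ldots,G_N$ be disjoint transverse graphs, each with at most $m$ vertices and with $\|G_i\|<\epsilon$, whose union is $a$-separated. Then some $G_i$ has at least $-\chi(G_i)-24$ boundary cycles $b$ with $\int_b\lambda\le0$.
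\end{corollary}

\begin{proof}
Take $\epsilon$ and $N$ from Theorem~\ref{thm:cap} for $(Y',\lambda_*,C_0)$, with $O=\emptyset$. The hypotheses on the graphs, and each inequality $\int_b\lambda>0$, persist under small perturbations. So we may assume that the graphs avoid $\mc{B}$. Then their images under $\psi_t$ for $|t|\le2a$ form a compact set disjoint from $\mc{B}$, near which $\lambda^{(k)}=\lambda$ when $k$ is large. Now apply Theorem~\ref{thm:cap} and \eqref{eqn:stokes} to a small nondegenerate perturbation of $\lambda^{(k)}$.
\end{proof}

\section{Linear growth}
\label{sec:growth}

We will turn Legendrian graphs into transverse graphs as follows. Suppose that several Legendrian arcs end on a short Reeb segment through a point $x$. Project them along the flow to a small transverse disc centered at $x$, and suppose that the projections meet only at $x$. For small $r$, the circle of radius $r$ crosses each projection once, transversally. Delete the parts of the arcs lying over the inside of this circle. Then lift the circle, or an arc of it, to a curve in $Y$ through the new endpoints, whose height over the disc is monotone between consecutive endpoints. We call this lift a {\em rail\/}.

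Consider two counterclockwise consecutive arcs, which originally ended at $\psi_t(x)$ and $\psi_{t'}(x)$. Let $c$ be the part of the rail from the first to the second. Since the arcs are Legendrian, Stokes' theorem shows that $\int_c\lambda$ equals $t'-t$ plus the area of the sector between the projections. Thus
\begin{equation}
\label{eqn:rail}
\int_c\lambda>t'-t,\qquad\int_c|\lambda|\le|t'-t|+O(r).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:growth}.]
We may assume that for each $T$ there are only finitely many chords of length at most $T$. It is then enough to show that the gaps in the set of chord lengths are bounded. Suppose that they are not.

By \cite{cc1,cc2}, the knot $\mc{K}$ has a chord, say of length $\ell$. Let
\[
\Lambda=\bigcup_{j=0}^{25}\psi_{j\ell}(\mc{K}).
\]
This is a connected union of $26$ Legendrian circles, which meet in finitely many points $x_1,\ldots,x_v$. In particular $\chi(\Lambda)\le-25$. The chord lengths of $\Lambda$ do not accumulate at zero, so $\Lambda$ is $2a$-separated for some $a>0$.

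Let $G$ be the transverse graph obtained from $\Lambda$ by inserting a closed rail of radius $r$ at each $x_j$. Its number of vertices $m$ does not depend on $r$, and $\|G\|=O(r)$. We have $\chi(G)=\chi(\Lambda)-v$. Exactly $v$ boundary cycles run along the insides of the rails. Every other boundary cycle consists of Legendrian arcs and counterclockwise pieces of rails, so by \eqref{eqn:rail} the integral of $\lambda$ over it is positive. Hence the number of boundary cycles with $\int_b\lambda\le0$ is at most $v$, which is less than $-\chi(G)-24$.

Let $\epsilon$ and $N$ be given by Corollary~\ref{cor:packing}. Choose $0=t_1<\cdots<t_N$ inductively, taking each $t_j$ with $j>1$ to be the midpoint of a very long gap. We can arrange that every $t_j-t_i$ with $i<j$ has distance more than $25\ell+4a$ from zero and from all chord lengths of $\mc{K}$. The sets $\psi_{t_i}(\Lambda)$ are then disjoint, and their union is $2a$-separated. So for $r$ small, the graphs $\psi_{t_i}(G)$ are disjoint and their union is $a$-separated. Since the flow preserves $\lambda$, these graphs contradict Corollary~\ref{cor:packing}.
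\end{proof}

\section{Arcs between Reeb orbits: rational case}
\label{sec:rational}

\begin{definition}
A {\em quiet arc\/} is a compact Legendrian arc $\kappa$, with endpoints $x_1,x_2$ on embedded Reeb orbits $\gamma_1,\gamma_2$, whose interior has only finitely many chords. We require $\kappa$ to be embedded, except that it may close up to a smooth knot.
\end{definition}

Fix a quiet arc $\kappa$. Note that its interior meets no Reeb orbit. Let $p_i$ be the period of $\gamma_i$, and let $\theta_i\in\R$ be its rotation number in some trivialization. The goal of this section is:

\begin{proposition}
\label{prop:rational}
The numbers $p_1/p_2$, $\theta_1$ and $\theta_2$ are irrational. In particular $\gamma_1\neq\gamma_2$.
\end{proposition}

Fix $a>0$ such that $\kappa$ is $4a$-separated. Fix a positive integer $q$ such that $q\theta_i\in\Z$ whenever $\theta_i$ is rational. Given $\eta>0$, call a number $\tau>1/\eta$ an {\em $\eta$-return\/} if for $i=1,2$ we can write
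\begin{equation}
\label{eqn:return}
\tau=n_ip_i+\delta_i,\qquad n_i\theta_i=w_i+\nu_i,
\end{equation}
with $n_i\in q\Z$, $w_i\in\Z$ and $|\delta_i|,|\nu_i|<\eta$. By recurrence for a linear flow on a torus, $\eta$-returns exist for every $\eta$.

Let $N$ be given, let $\eta$ be small, and let $\tau$ be an $\eta$-return. Consider the arcs
\[
\kappa_j=\psi_{j\tau}(\kappa),\qquad 0\le j<30N.
\]
The endpoints of $\kappa_j$ are $\psi_{j\delta_i}(x_i)$. Let $D_i$ be a small transverse disc centered at $x_i$, let $g_i$ be the germ of its return map, and let $c_i$ be the projection to $D_i$ of the germ of $\kappa$ at its $i^{th}$ end. Then the $i^{th}$ end of $\kappa_j$ projects to $g_i^{jn_i}(c_i)$. Because $\kappa$ is quiet, the germs $g_i^n(c_i)$ for $n\in\Z$ are pairwise disjoint away from $x_i$.

\begin{lemma}
\label{lem:order}
If $\eta$ is small, then as $j$ runs from $0$ to $30N-1$, the germs $g_i^{jn_i}(c_i)$ move monotonically around $x_i$, and their tangent rays make less than half a turn. If $\theta_i$ is rational, then the sense of this motion does not depend on $\tau$.
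\end{lemma}

\begin{proof}
If $\theta_i$ is irrational, then the derivative of $g_i^{n_i}$ is conjugate to the rotation by $2\pi\nu_i$, where $0<|\nu_i|<\eta$. The claim follows.

If $\theta_i$ is rational, then the derivative of $g_i^q$ fixes a ray, and hence also the opposite ray. Pass to the universal cover of the punctured disc, and take the lift $\tilde{g}$ of $g_i^q$ which fixes the lifts of these directions. The tangent angles of the germs $\tilde{g}^n(\tilde{c}_i)$ are either constant or confined to an open half turn. Disjoint germs in the cover are linearly ordered, and $\tilde{g}$ preserves this order. So the whole sequence $\tilde{g}^n(\tilde{c}_i)$ is strictly monotone.
\end{proof}

Divide the arcs $\kappa_j$ into $N$ groups of $30$ consecutive ones. Join the arcs of each group, at each of the two ends, by a rail of radius $r$ which meets them in order and extends slightly past the first and the last. We call the resulting graphs $G_1,\ldots,G_N$ {\em ladders\/}, and the truncated arcs their {\em rungs\/}. Each ladder has $64$ vertices and Euler characteristic $-28$. Let $\varsigma=1$ if the motion at $x_1$ in Lemma~\ref{lem:order} is counterclockwise, and $\varsigma=-1$ otherwise.

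\begin{lemma}
\label{lem:ladder}
Given $\epsilon$ and $N$, if $\eta$ is sufficiently small, and $r$ is sufficiently small depending on $\tau$, then:
\begin{description}
\item{(a)} The ladders are disjoint transverse graphs with $\|G_k\|<\epsilon$, and their union is $a$-separated.
\item{(b)} If the motions at $x_1$ and $x_2$ have the same sense, then each ladder has two boundary cycles.
\item{(c)} If they have opposite senses, then all but one of the boundary cycles of a ladder are {\em rectangles\/}, formed by two consecutive rungs and two pieces of rail. Each rectangle $b$ satisfies $\int_b\lambda>\varsigma(\delta_1-\delta_2)$.
\end{description}
\end{lemma}

\begin{proof}
(a) By \eqref{eqn:rail} we have $\|G_k\|\le60\eta+O(r)$. Take $\eta$ so small that $60N\eta<a$, and that $\tau-3a$ exceeds the lengths of all chords of the interior of $\kappa$. Recall that $\kappa$ is $4a$-separated. It follows that every intersection point of two arcs $\kappa_j$, and every chord of $\bigcup_j\kappa_j$ of length at most $3a$, lies in one of the segments $\{\psi_t(x_i):|t|\le30N\eta\}$. By compactness, for $r$ small, any chord of the union of the ladders of length at most $2a$ lies in a small flow box around one of these segments. But there the ladders project injectively to $D_i$, by Lemma~\ref{lem:order}. This includes the case $x_1=x_2$, in which the two families of tangent rays are opposite and each makes less than half a turn.

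(b), (c) Number the rungs of a ladder modulo $30$. A boundary cycle arriving at a rail leaves along the next rung in the counterclockwise order. If the senses agree, then a round trip changes the number of the rung by $\pm2$, so there are two cycles. If they are opposite, then a round trip closes up, which gives $29$ rectangles and one more cycle. The inequality follows from \eqref{eqn:rail}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rational}.]
Take $\epsilon$ and $N$ from Corollary~\ref{cor:packing} with $m=64$, and take $\eta$ as in Lemma~\ref{lem:ladder}. For every $\eta$-return, some ladder has at least four boundary cycles with $\int_b\lambda\le0$. So the two senses are opposite, and
\begin{equation}
\label{eqn:sign}
\varsigma(\delta_1-\delta_2)<0.
\end{equation}
If $p_1/p_2$ is rational, then $\delta_1-\delta_2=n_2p_2-n_1p_1$ vanishes when $\eta$ is small, contradicting \eqref{eqn:sign}.

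If $\theta_1$ or $\theta_2$ is rational, then by Lemma~\ref{lem:order}, $\varsigma$ is the same for all $\eta$-returns. By \eqref{eqn:sign}, so is the sign of $\delta_1-\delta_2$. But let $\tau$ be an $\eta$-return, and let $\tau'$ be an $\eta'$-return with $\eta'$ sufficiently small. Then $\tau'-\tau$ is an $\eta$-return for which this sign is opposite to that of $\tau$.
\end{proof}

\section{Arcs between Reeb orbits: irrational case}
\label{sec:irrational}

It remains to show that a quiet arc can exist only for very special flows.

\begin{proposition}
\label{prop:irrational}
If $\kappa$ is a quiet arc, then $\gamma_1$ and $\gamma_2$ are the only embedded Reeb orbits.
\end{proposition}

We will use the following theorem of Eliashberg and Hofer \cite{eh}, stated as in \cite[Thm.\ 1]{gz} up to scaling. Let $\mc{Z}(\delta)$ denote the cylinder $\{\rho<\delta\}$ in $\R^3$, with the contact form $dz+\rho\,d\varphi$.

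\begin{theorem}[Eliashberg-Hofer]
\label{thm:eh}
Let $X$ be a compact connected $3$-manifold with a contact form, whose boundary is a sphere. Suppose that a collar of $\partial X$ embeds in $\mc{Z}(\delta)$, preserving the contact forms, with image on the bounded side of the image of $\partial X$. If $X$ has no contractible Reeb orbit of period less than $\delta$, then $X$ is a ball.
\end{theorem}

Call a boundary component of a contact $3$-manifold with corners a {\em can\/} if it has the form $\Delta_-\cup V\cup\Delta_+$, where $\Delta_-$ and $\Delta_+$ are disjoint transverse discs through which the Reeb flow enters and exits respectively, and $V$ is an annulus of Reeb segments from $\partial\Delta_-$ to $\partial\Delta_+$. The two discs have the same area by Stokes' theorem, and we call this the area of the can.

\begin{lemma}
\label{lem:can}
Let $X$ be a compact connected $3$-manifold with a contact form, whose boundary is a nonempty union of cans of area less than $\delta$. If $X$ has no Reeb orbit of period less than $\delta$, then $X$ is homeomorphic to $S^3$ with finitely many balls removed.
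\end{lemma}

\begin{proof}
For each can, identify $\Delta_-$ with a round disc $D$ by an area-preserving diffeomorphism. The flow transports this to an identification near $\partial\Delta_+$, which extends to an area-preserving diffeomorphism $\Delta_+\to D$ by Moser's theorem. Then the contact form restricts to $\Delta_\pm$ as $dz_\pm+\rho\,d\varphi$, where we can choose the functions $z_\pm$ so that near $\partial D$, the difference $z_+-z_-$ is the transit time. Attaching a flow box $[0,T]\times\Delta_+$ to $X$ changes neither the topology nor the Reeb orbits, and adds $T$ to $z_+$. So we may assume that $z_+>z_-$ everywhere. A neighborhood of the can is then identified, by means of the flow, with a neighborhood of the boundary in the region $Q=\{z_-\le z\le z_+\}\subset\mc{Z}(\delta)$.

Along one can, glue in the shell between $\partial Q$ and a smooth sphere in $\mc{Z}(\delta)$ which encloses $Q$. This creates no Reeb orbits. For each of the other cans, embed $Q$ in a round $S^3$ so large that trajectories leaving $Q$ take time more than $\delta$ to return, and glue in the complement of $Q$. This creates no Reeb orbit of period less than $\delta$. By Theorem~\ref{thm:eh}, the resulting manifold is a ball.
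\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:irrational}.]
Suppose that there is a third embedded Reeb orbit $\gamma_3$. Apply Proposition~\ref{prop:surgery} with $\gamma_1\cup\gamma_2\cup\gamma_3\subset\mc{B}$. Below, conditions on $\rho$ refer only to the collars for $\gamma_1$ and $\gamma_2$. By Proposition~\ref{prop:rational}, the flow in these collars is linear with irrational slopes $\theta_1$ and $\theta_2$.

Let $M\subset Y'$ be the region containing $Y\setminus\mc{B}$ which is bounded by the two tori $T_1,T_2$ where $\rho=-2$. The surgery at $\gamma_3$ gives $M$ an $\R P^3$ summand, so $H_1(M)$ has torsion. We will show in four steps that $H_1(M)$ is torsion free.

{\em Step 1.\/} We find a capped rectangle. Take $\epsilon$ and $N$ from Theorem~\ref{thm:cap} for $Y'$, with $O=\{-3<\rho<0\}$, $Z=\{-2\le\rho\le-1\}$ and $m=64$. Take $\eta$ as in Lemma~\ref{lem:ladder}, and such that $12\eta<\min(p_1,p_2,1/C_0)$. Choose $\eta$-returns $\tau$ and $\tau'$ with $n_1'>n_1$ and $|\nu_1'|<|\nu_1|$. Then $(n_1,w_1)$ and $(n_1',w_1')$ are linearly independent.

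If $k$ is large, then for both $\tau$ and $\tau'$, Lemma~\ref{lem:ladder} remains true when the ladders are built using the flow of $\lambda^{(k)}$. Indeed, the construction involves only trajectories of bounded length starting near $\kappa$. These stay away from the orbits in $\mc{B}$ other than $\gamma_1$ and $\gamma_2$, so along them the flows converge in $C^1$, by Proposition~\ref{prop:surgery}(a). The projected ends of the arcs $\kappa_j$ have distinct tangent rays, because $\nu_i\neq0$. Hence they remain disjoint in a punctured neighborhood of $x_i$ which does not depend on $k$. Outside such neighborhoods, the absence of intersections and of short chords is an open condition.

Fix such a $k$. Choose the rails in a torus $\{\rho=\pi r^2\}$ with $\pi r^2<\rho_k$, so that all of the rungs are images under the flow of one truncated arc. The collars $\{-3\le\rho\le\rho_k\}$ are invariant and contain no Reeb orbit. So by the standard genericity argument (cf.\ \cite[Appendix]{abw}), we can make $\lambda^{(k)}$ nondegenerate by multiplying it by a function which is $C^\infty$-close to $1$ and equals $1$ on these collars. For the rest of the proof, $\lambda$, $R$ and $\psi_t$ refer to this perturbed form, and we redefine the rungs using its flow. Their ends do not move, and the hypotheses of Theorem~\ref{thm:cap} hold if the perturbation is small.

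By Theorem~\ref{thm:cap}, some ladder for $\tau$ has at least four boundary cycles with caps disjoint from $Z$. By Lemma~\ref{lem:ladder}(b),(c), one of these cycles is a rectangle. The same holds for $\tau'$.

{\em Step 2.\/} We construct an immersed annulus. The cap gives a transversely immersed rectangle in $M\setminus Z$, bounded by a rung $e$, the rung $\psi_\tau(e)$, and two pieces of rail. Extend $e$ across both collars to $\partial M$, transversally to the tori, and with $t$ and $\varphi$ constant in $Z$. This also extends $\psi_\tau(e)$.

In the universal cover of the $i^{th}$ collar, Reeb trajectories are labeled by $\rho$ and $\varphi-\theta_it$. By \eqref{eqn:return}, the lifts of $e$ and $\psi_\tau(e)$ which are joined by the rail project to two graphs over the $\rho$ axis, which differ by the constant $\nu_i\neq0$. Lifting the strip between these graphs, we extend the rectangle transversely to $\partial M$.

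The map $\psi_\tau$ takes one long side of the extended rectangle to the other. As seen along the flow, the rectangle lies to the left of one of these sides and to the right of the other. So after pushing it along the flow by a suitable function, equal to $\tau$ on $e$ and to $0$ near $\psi_\tau(e)$, it closes up to a transversely immersed annulus $A$ from $T_1$ to $T_2$. Its boundary on $T_i$ has class $\pm(n_i,w_i)$ in the coordinates $(t,\varphi)$. Since $Z$ is invariant, only the two ends of $A$ meet $Z$. After a further push along the flow, we may assume that $A$ is {\em linear\/} in $Z$, meaning that there it consists of products of straight closed curves with the $\rho$ interval. By \eqref{eqn:model} and Stokes' theorem,
\begin{equation}
\label{eqn:area}
\int_Ad\lambda=\big|(n_1p_1+2\nu_1)-(n_2p_2+2\nu_2)\big|<6\eta.
\end{equation}

{\em Step 3.\/} We replace $A$ by an embedded annulus, using a form of Fried's resolution of double curves \cite{fried}. The flow defines a local diffeomorphism $\R\times A\to M$. Push forward along it a compactly supported form $g(t)\,dt$ on the $\R$ factor, with $g\ge0$ and integral $1$. The result is a closed $1$-form dual to $[A]\in H_2(M,\partial M)$, which is positive on $R$ wherever it is nonzero. It is the differential of a map $M\to\R/\Z$. A regular fiber $S$ of this map is an embedded transverse surface, which is homologous to $A$ and linear in $Z$.

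The surfaces $S$ and $A$ have the same area, since $\lambda$ is closed on $\partial M$. Their tangent bundles are both isomorphic to the restriction of the contact structure, so both Euler characteristics are computed by its Euler class relative to $\partial_\rho$. Thus $\chi(S)=0$. The components of $\partial S$ on $T_i$ are parallel and coherently oriented, and on each of them
\[
\left|\int\lambda\right|=\frac{n_ip_i+2\nu_i}{\gcd(n_i,w_i)}\ge p_i-2\eta>6\eta.
\]
By Stokes' theorem and \eqref{eqn:area}, every component of $S$ therefore meets both $T_1$ and $T_2$. Since $\chi(S)=0$, every component is an annulus. Let $F$ be one of them, and let $F'$ be obtained in the same way from $\tau'$. Both have area less than $6\eta$, and they have different slopes on $T_1$.

{\em Step 4.\/} We cut $M$ along the two annuli. Put them in general position, keeping them linear in $Z$. On each torus $T_i$, all points of $F\cap F'$ have the same sign. So every arc of $F\cap F'$ runs from $T_1$ to $T_2$, and there is at least one such arc. Any circle of $F\cap F'$ is therefore contractible in both annuli.

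Such circles can be removed. Take one which is innermost in $F'$, and let $D\subset F$ and $D'\subset F'$ be the discs that it bounds. Both discs orient the circle so that the integral of $\lambda$ is positive, so they lie on the same side of it as seen along the flow. Hence $(F\setminus D)\cup D'$ can be smoothed and pushed off $D'$ to give an embedded transverse annulus. This has the same boundary and area as $F$, and meets $F'$ in fewer circles.

Now the arcs of $F\cap F'$ cut the annuli into rectangles, and the boundaries of the annuli cut $T_1$ and $T_2$ into parallelograms. The four rectangles along the sides of a parallelogram in $T_1$ form a tube, which ends on a parallelogram in $T_2$. So a regular neighborhood of $\partial M\cup F\cup F'$ is $T^2\times[0,1]$ with some balls removed. Likewise, each boundary component of the manifold $X$ obtained by cutting $M$ along $F\cup F'$ is the surface of a cube.

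On each cube, $R$ is tangent to the two parallelograms, enters through two adjacent rectangles, and exits through the other two. A trajectory starting near the boundary of the entrance disc reaches the exit disc near its boundary, either by crossing a corner or by running parallel to one of the parallelograms. Round the crease in each of the two discs, and delete the trajectories that start in a thin collar of the boundary of the entrance disc. This turns each cube into a can of area less than $12\eta<1/C_0$, without changing the topology of $X$.

Our contact form is controlled, so it has no Reeb orbit of period less than $1/C_0$. By Lemma~\ref{lem:can}, every component of $X$ is $S^3$ with balls removed. It follows that $M$ is a connected sum of $T^2\times[0,1]$ with copies of $S^1\times S^2$. Thus $H_1(M)$ is torsion free, which is the desired contradiction.
\end{proof}

We can now prove the main theorem. The last paragraph of the proof is a recurrence argument on a surface of section, of the kind used in \cite{chr}.

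\begin{proof}[Proof of Theorem~\ref{thm:main}.]
Suppose that $\mc{K}$ has finitely many simple chords. Then only finitely many points of $\mc{K}$ are endpoints of chords. A chord which does not lie on a Reeb orbit is determined by its endpoints, so there are finitely many such chords. By Theorem~\ref{thm:growth}, the set of points of $\mc{K}$ which lie on Reeb orbits is therefore nonempty. This set is finite, and it divides $\mc{K}$ into quiet arcs.

By Propositions~\ref{prop:rational} and~\ref{prop:irrational}, there are exactly two embedded Reeb orbits $\gamma_1$ and $\gamma_2$, and each of these arcs joins one to the other. So $\mc{K}$ meets the two orbits alternately, and each orbit contains a simple chord. For a contact form with exactly two embedded Reeb orbits, it is shown in \cite[Cors.\ 1.3 and 1.10]{chhl} that $Y$ is $S^3$ or a lens space, and that $\gamma_2$ bounds a disc-like global surface of section. Let $D$ be the interior of this disc. The return map $f$ preserves the finite area $d\lambda$, and its only periodic point is a fixed point $o$, which lies on $\gamma_1$. The flow defines a covering map $\R\times D\to Y\setminus\gamma_2$, whose deck group acts on $D$ by the powers of $f$.

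It remains to rule out a chord which is not contained in $\gamma_1\cup\gamma_2$. Suppose that there is one, and lift it to $\R\times D$. Starting from its two endpoints, lift the subarcs of $\mc{K}\setminus\gamma_2$ which lead to $\gamma_1$. If the two lifted arcs overlap, then the part between the endpoints of the chord projects to a loop in $D$. Otherwise the two arcs together do, since both projections end at $o$. In either case the loop has finitely many multiple points, so it contains a simple closed curve $c$. For $j$ large, any point of $c\cap f^j(c)$ gives a long chord of $\mc{K}$, which must lie on a Reeb orbit. So $c\cap f^j(c)\subset\{o\}$ for all large $j$. The open discs bounded by $c$ and $f^j(c)$ are then disjoint or strictly nested, and they cannot be strictly nested because they have equal area. Thus they are disjoint for all large $j$, which contradicts Poincar\'e recurrence.
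\end{proof}

\begin{thebibliography}{99}

\bibitem{ahlfors} L. Ahlfors, {\em Zur Theorie der \"Uberlagerungsfl\"achen\/}, Acta Math. {\bf 65} (1935), 157--194.

\bibitem{abw} P. Albers, B. Bramham and C. Wendl, {\em On non-separating contact hypersurfaces in symplectic 4-manifolds\/}, Algebr. Geom. Topol. {\bf 10} (2010), 697--737.

\bibitem{arnold} V. I. Arnold, {\em First steps in symplectic topology\/}, Russian Math. Surveys {\bf 41} (1986), 1--21.

\bibitem{bc} F. Bro\'ci\'c and D. Cant, {\em Lengths of Reeb chords and Viterbo restriction\/}, arXiv:2606.16270.

\bibitem{cdhr} V. Colin, P. Dehornoy, U. Hryniewicz and A. Rechtman, {\em Generic properties of 3-dimensional Reeb flows: Birkhoff sections and entropy\/}, Comment. Math. Helv. {\bf 99} (2024).

\bibitem{chr} V. Colin, U. Hryniewicz and A. Rechtman, {\em Homoclinic orbits, Reeb chords and nice Birkhoff sections for Reeb flows in 3D\/}, arXiv:2501.11725.

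\bibitem{cm} G. Contreras and M. Mazzucchelli, {\em Existence of Birkhoff sections for Kupka-Smale Reeb flows of closed contact 3-manifolds\/}, Geom. Funct. Anal. {\bf 32} (2022), 951--979.

\bibitem{chhl} D. Cristofaro-Gardiner, U. Hryniewicz, M. Hutchings and H. Liu, {\em Contact three-manifolds with exactly two simple Reeb orbits\/}, Geom. Topol. {\bf 27} (2023), 3801--3831.

\bibitem{chp} D. Cristofaro-Gardiner, M. Hutchings and D. Pomerleano, {\em Torsion contact forms in three dimensions have two or infinitely many Reeb orbits\/}, Geom. Topol. {\bf 23} (2019), 3601--3645.

\bibitem{chram} D. Cristofaro-Gardiner, M. Hutchings and V. Ramos, {\em The asymptotics of ECH capacities\/}, Invent. Math. {\bf 199} (2015), 187--214.

\bibitem{eh} Y. Eliashberg and H. Hofer, {\em A Hamiltonian characterization of the three-ball\/}, Differential Integral Equations {\bf 7} (1994), 1303--1324.

\bibitem{fried} D. Fried, {\em Transitive Anosov flows and pseudo-Anosov maps\/}, Topology {\bf 22} (1983), 299--303.

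\bibitem{geiges} H. Geiges, {\em An introduction to contact topology\/}, Cambridge University Press, 2008.

\bibitem{gz} H. Geiges and K. Zehmisch, {\em Reeb dynamics detects odd balls\/}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) {\bf 15} (2016), 663--681.

\bibitem{gzhou} K. Guo and Z. Zhou, {\em The Arnol'd chord conjecture for $ST^*T^3$\/}, arXiv:2606.15318.

\bibitem{hwz} H. Hofer, K. Wysocki and E. Zehnder, {\em Properties of pseudo-holomorphic curves in symplectisations II: embedding controls and algebraic invariants\/}, Geom. Funct. Anal. {\bf 5} (1995), 270--328.

\bibitem{bn} M. Hutchings, {\em Lecture notes on embedded contact homology\/}, in Contact and symplectic topology, Bolyai Soc. Math. Stud. {\bf 26} (2014), 389--484.

\bibitem{beyond} M. Hutchings, {\em Beyond ECH capacities\/}, Geom. Topol. {\bf 20} (2016), 1085--1126.

\bibitem{elementary} M. Hutchings, {\em Elementary spectral invariants and quantitative closing lemmas for contact three-manifolds\/}, arXiv:2208.01767.

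\bibitem{cc1} M. Hutchings and C. H. Taubes, {\em Proof of the Arnold chord conjecture in three dimensions I\/}, Math. Res. Lett. {\bf 18} (2011), 295--313.

\bibitem{cc2} M. Hutchings and C. H. Taubes, {\em Proof of the Arnold chord conjecture in three dimensions, II\/}, Geom. Topol. {\bf 17} (2013), 2601--2688.

\bibitem{mohnke} K. Mohnke, {\em Holomorphic disks and the chord conjecture\/}, Ann. of Math. {\bf 154} (2001), 219--222.

\bibitem{rt} T. Rivi\`ere and G. Tian, {\em The singular set of 1-1 integral currents\/}, Ann. of Math. {\bf 169} (2009), 741--794.

\bibitem{shelukhin} E. Shelukhin, {\em On orderability and the chord conjecture\/}, arXiv:2608.10493.

\bibitem{sikorav} J.-C. Sikorav, {\em Some properties of holomorphic curves in almost complex manifolds\/}, in Holomorphic curves in symplectic geometry, Progr. Math. {\bf 117} (1994), 165--189.

\bibitem{taubes} C. H. Taubes, {\em The Seiberg-Witten equations and the Weinstein conjecture\/}, Geom. Topol. {\bf 11} (2007), 2117--2202.

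\end{thebibliography}

\end{document}
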